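\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\gen}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\red}{\mathfrak{r}}
\newcommand{\RP}{\mathbb{RP}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\nb}{nb}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Multiplicity one and genus bounds for Heegaard sweepouts]
{Multiplicity one and genus bounds for min--max surfaces
arising from Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

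\begin{abstract}
We consider the Simon--Smith min--max construction for an arbitrary
Heegaard splitting of a closed oriented $3$--manifold. For bumpy metrics
we prove that the width is attained by a two--sided minimal surface of
multiplicity one and Morse index one. For general metrics, a component can
be multiple or one--sided only if it, or its double cover, has a positive
Jacobi field, and Ketover's genus bound improves by the number of
one--sided components. This settles the multiplicity one conjecture for
Heegaard sweepouts. It also gives the genus estimate announced by Pitts and
Rubinstein for bumpy metrics, and for all metrics when the splitting is
unstabilized and the manifold has no $\RP^3$ summand.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Min--max surfaces}
Let $(M,g)$ be a closed, connected, oriented Riemannian $3$--manifold and
let $H\subset M$ be a Heegaard surface of genus $\gen_0$. Neither $M$ nor
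$H$ is assumed to be irreducible. We write $|S|$ for the area of $S$.

Fix a singular foliation $\{H_t\}_{t\in[0,1]}$ of $M$ such that $H_t$ is
isotopic to $H$ for $0<t<1$, the leaves $H_0,H_1$ are spines of the two
handlebodies, and $|H_t|\to0$ as $t\to0,1$. The saturated set $\Lambda_H$
which it generates consists of the families $\Sigma_t=\psi(t,H_t)$, where
$\psi$ is smooth and $\psi(t,\cdot)\in\Diff_0(M)$. Its \emph{width} is
\[
W=W(g)=\inf_{\{\Sigma_t\}\in\Lambda_H}\ \max_t|\Sigma_t|>0 .
\]
A \emph{min--max sequence} is a sequence of slices $\Sigma^j_{t_j}$ of
families in $\Lambda_H$ with $\max_t|\Sigma^j_t|\to W$ and
$|\Sigma^j_{t_j}|\to W$. A \emph{minimal cycle} is a varifold
$\sum_in_i\Gamma^i$, where the $n_i$ are positive integers and the
$\Gamma^i$ are disjoint, closed, connected, embedded minimal surfaces. We
denote by $\cO$ and $\cN$ the sets of indices of the orientable and of the
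non--orientable components. Since $M$ is oriented, these are the two--sided
and the one--sided components. The genus $\gen$ of a non--orientable surface
is its number of cross caps.

\begin{theorem}[Simon--Smith, see \cite{CD,DP,K1}]\label{t:SS}
Some min--max sequence converges to a minimal cycle of mass $W$ which
satisfies the bound \eqref{e:K} below.
\end{theorem}

\subsection{Genus bounds and multiplicity}
De Lellis and Pellandini \cite{DP} proved that
\begin{equation}\label{e:DP}
\sum_{i\in\cO}\gen(\Gamma^i)
+\frac12\sum_{i\in\cN}\bigl(\gen(\Gamma^i)-1\bigr)\le\gen_0 .
\end{equation}
Ketover \cite{K1} inserted the multiplicities and obtained
\begin{equation}\label{e:K}
\sum_{i\in\cO}n_i\gen(\Gamma^i)
+\frac12\sum_{i\in\cN}n_i\bigl(\gen(\Gamma^i)-1\bigr)\le\gen_0 .
\end{equation}
The estimate announced by Pitts and Rubinstein \cite{PR} is stronger:
\begin{equation}\label{e:PR}
\sum_{i\in\cO}n_i\gen(\Gamma^i)
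+\frac12\sum_{i\in\cN}n_i\gen(\Gamma^i)\le\gen_0 .
\end{equation}
An example in \cite{DP} shows that \eqref{e:PR} does not follow from the
almost minimizing property, on which the proofs of \eqref{e:DP} and
\eqref{e:K} rest.

We approach \eqref{e:PR} by controlling the multiplicities. Wang and Zhou
\cite{WZ} proved that unstable two--sided components can be taken with
multiplicity one, and one--sided components with stable double cover.
Ketover \cite[Conjecture 3]{K2} conjectured that for bumpy metrics the
stable two--sided components have multiplicity one as well, and that in
general a multiple component has a Jacobi field. This question is recorded
as open in \cite{KLS}. There, strongly irreducible splittings are treated by
running min--max in suitable subdomains, after earlier work of Ketover and
Liokumovich \cite{KL} which includes sweepouts of $S^3$ by spheres.
Multiplicity one is known in the Allen--Cahn and Almgren--Pitts theories
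\cite{CM,Zh}, but those theories do not respect the genus $\gen_0$.

\begin{theorem}\label{t:bumpy}
If $g$ is bumpy, some min--max sequence for $\Lambda_H$ converges with
multiplicity one to a closed, embedded, two--sided minimal surface of area
$W$, Morse index exactly one and genus at most $\gen_0$.
\end{theorem}

The surface may be disconnected, in which case genus and index are summed
over its components. In the next statement $\tilde\Gamma^i$ is $\Gamma^i$
for $i\in\cO$, and the orientable double cover of $\Gamma^i$ for $i\in\cN$.

\begin{theorem}\label{t:main}
For every metric $g$, some min--max sequence for $\Lambda_H$ converges to a
minimal cycle $\sum_in_i\Gamma^i$ with the following properties.
\begin{itemize}
\item[(a)] If $i\in\cN$, then $n_i$ is even. If $n_i\ge2$, then
$\tilde\Gamma^i$ has a positive Jacobi field.
\item[(b)] $\sum_i\ind\tilde\Gamma^i\le1\le
\sum_i(\ind\tilde\Gamma^i+\nul\tilde\Gamma^i)$.
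\item[(c)] We have
\begin{equation}\label{e:new}
\sum_{i\in\cO}n_i\gen(\Gamma^i)
+\frac12\sum_{i\in\cN}n_i\bigl(\gen(\Gamma^i)-1\bigr)+\#\cN\le\gen_0 .
\end{equation}
\item[(d)] If $H$ is not stabilized, then $n_i\le2$ unless $\Gamma^i$ is a
sphere or a projective plane.
\end{itemize}
\end{theorem}

\begin{corol}\label{c:PR}
This cycle satisfies \eqref{e:PR} in each of the following cases:
\begin{itemize}
\item[(i)] no embedded one--sided minimal surface has a positive Jacobi
field on its double cover (for instance, $g$ is bumpy);
\item[(ii)] $g$ is arbitrary, $H$ is not stabilized (for instance, it has
minimal genus), and $M$ has no $\RP^3$ summand.
\end{itemize}
\end{corol}

\begin{remark}
We do not prove \eqref{e:PR} in full generality. The case which remains is
that of a one--sided component with multiplicity at least four and with a
positive Jacobi field on its double cover. We make no claim about families
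with more than one parameter.
\end{remark}

\subsection{An example}
Give $F\times S^1$ a warped metric $w(s)^2g_F+ds^2$, where $w$ has a unique
and nondegenerate minimum at $s=0$. The fiber $F_0$ is strictly stable and
is the only surface of least area in its isotopy class. For the saturated
set generated by the constant family which consists of two disjoint fibers,
the min--max limit is $2F_0$. Thus Theorem \ref{t:main} must use the
Heegaard hypothesis.

Suppose instead that two such sheets belong to a Heegaard surface. They are
then joined by thin tubes, which the varifold limit does not see. After
sliding the tubes we can expect one of them to be vertical, and widening it
removes both sheets. The difficulty is that this must be done consistently
along a whole interval of slices, while the tubes are knotted and run
through one another. We solve it by attaching to each slice a discrete
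invariant which records the tubes and ignores the superfluous sheets.

Several ingredients come from earlier work. Opening necks near a strictly
stable surface is the idea behind the interpolation theorem of \cite{KLS},
and the retraction of Lemma \ref{l:squeeze} is that of Marques and Neves
\cite{MN1}. Comparing the widths of nearby metrics is in the spirit of
\cite{IMN}. Our invariant is a generalized Heegaard splitting, and the
operations on it are weak reduction \cite{CG} and amalgamation \cite{Schu};
sequences of such operations were studied by Bachman \cite{Ba}. That the
invariant is well defined depends on theorems of Scharlemann \cite{Sc} and
of Freedman and Scharlemann \cite{FS}.

\subsection{Plan of the paper}
Section \ref{s:prel} lists the results which we quote and states a precise
theorem for generic metrics. Section \ref{s:overview} reduces it to a
topological statement, Proposition \ref{p:inv}, and a geometric one,
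Proposition \ref{p:descent}. The first is proved in Sections \ref{s:moves}
and \ref{s:unique}, the second in Sections \ref{s:squeeze} and
\ref{s:descent}. Section \ref{s:genus} derives the genus bounds.

\section{Preliminaries and statement of the result}\label{s:prel}

\subsection{Notation}
We call a connected minimal surface $\Gamma$ \emph{stable} if $\tilde\Gamma$
is stable. A metric is \emph{bumpy} if no closed immersed minimal surface has
a nontrivial Jacobi field. We call it \emph{generic} if, in addition, the
areas of its closed connected embedded minimal surfaces are linearly
independent over $\mathbb Q$. Generic metrics are dense in the smooth
topology; see \cite{Wh2} and \cite[Proposition 8.6]{MN2}.

A \emph{colored surface} is a closed surface $S\subset M$, possibly empty or
disconnected, together with a decomposition $M=\Omega_0\cup\Omega_1$ into
compact submanifolds with
$\Omega_0\cap\Omega_1=\partial\Omega_0=\partial\Omega_1=S$. The components
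of $\Omega_i$ are the \emph{regions} of color $i$. We color $H_t$ by putting
$H_0$ in $\Omega_0$. A \emph{path} is a smooth isotopy of colored surfaces.
The symbol $\nb$ denotes a thin regular neighborhood.

\subsection{Compactness and relative min--max}

\begin{theorem}[\cite{Wh1,Sh,ACS}]\label{t:cpt}
Let $g_k\to g$ smoothly, and let $S_k$ be closed, connected, embedded
$g_k$--minimal surfaces of bounded area and genus. A subsequence converges
to $n\Gamma$, where $\Gamma$ is a connected embedded $g$--minimal surface.
The convergence is smooth and $n$--sheeted away from finitely many points.
If $n=1$ it is smooth everywhere. If $n\ge2$, then $\tilde\Gamma$ has a
positive Jacobi field.
\end{theorem}

Recall also that if two distinct $g_k$--minimal surfaces converge smoothly to
$\Gamma$, their normalized difference subconverges to a nontrivial Jacobi
field, which has a sign if they are disjoint. Hence a bumpy metric has only
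finitely many minimal cycles of bounded mass satisfying \eqref{e:K}.

The following elementary lemma is proved in Appendix \ref{a:paths}.

\begin{lemma}\label{l:paths}
For all small $\eps>0$, the width $W$ is the infimum of $\max_t|\Sigma_t|$
over all paths from $H_\eps$ to $H_{1-\eps}$.
\end{lemma}

\begin{theorem}[{\cite[Theorems B and 7.2]{WZ}}]\label{t:WZ}
Consider a homotopy class, with fixed ends, of paths of colored surfaces of
genus $\gen_0$. If its width exceeds the areas of the ends, then this width
is the mass of a minimal cycle which satisfies \eqref{e:K} and whose
one--sided components have stable double covers.
\end{theorem}

\subsection{Heegaard splittings}
Let $T$ be a Heegaard surface of a compact orientable $3$--manifold $U$,
whose boundary may contain spheres. A \emph{bubble} of $T$ is an unknotted
handle inside a ball, that is, a stabilization. A properly embedded disk is
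\emph{essential} in $U$ if it is not parallel into $\partial U$. Such a disk
is \emph{aligned} with $T$ if it misses $T$, or if it meets $T$ transversally
in one circle which divides it into a vertical annulus of one compression
body and an essential disk of the other. We use three results.

\begin{itemize}
\item[(H1)] \cite[Theorem 1.3]{Sc} Given disjoint essential disks in $U$, we
can isotope $T$ so that all of them are aligned.
\item[(H2)] \cite[Theorem 1.6]{FS} Two properly isotopic essential disks,
both aligned with $T$, are related by a finite sequence of isotopies through
aligned disks, eyeglass twists and bubble moves. An eyeglass twist replaces
the disk by its image under a certain element of $\Diff_0(U)$ which preserves
$T$ and its sides. A bubble move isotopes the disk across one bubble of $T$.
\item[(H3)] A splitting of $F\times I$ which separates the two boundary
components is a level surface with bubbles. Any other splitting of
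$F\times I$, and any splitting of an orientable twisted $I$--bundle over a
closed surface, is obtained by adding bubbles to the splitting which has
$\nb(\partial U\cup\text{one fiber})$ as one side. See \cite{ST} for
products, \cite{He} for twisted bundles, and \cite{Wa1,BO} for the bases
$S^2$ and $\RP^2$. A splitting of a punctured $S^3$ is determined by its
genus and by the partition of the boundary \cite{Wa1}.
\end{itemize}

\subsection{States}
\begin{definition}
A \emph{tubing} of a colored surface $S$ is a pair of disjoint properly
embedded graphs $\tau_i\subset\Omega_i$ such that, for each region
$U\subset\Omega_i$, the closure $J_U$ of
$U\setminus\nb(\partial U\cup\tau_i)$ is a handlebody. Thus $\partial J_U$ is
a Heegaard surface of $U$. Two tubings are \emph{equivalent} if their
handlebodies are related by isotopies within the regions and by transfers of
bubbles from one region to another. An equivalence class $\xi$ is a
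\emph{state over $S$}.
\end{definition}

The \emph{realization} of a tubing is the colored surface with sides
\[
X_i=\bigl(\Omega_i\setminus\nb(\tau_i)\bigr)\cup\nb(\tau_{1-i}),
\qquad i=0,1 .
\]
Each side consists of handlebodies joined along a graph, so the realization
is a Heegaard surface of $M$. A colored Heegaard surface $\Sigma$ with the
empty tubing defines a state, which we also call $\Sigma$. An isotopy of $S$
carries the states over $S$ along with it.

Let $|S|<W$. Graphs which define isotopic handlebodies in $U$ are related by
isotopies and by slides of edges over one another and along $\partial U$
(see \cite[Section 2]{FS}). By general position the feet of $\tau_0$ and
$\tau_1$ never meet during these slides. Thin tubes follow such a motion
with an arbitrarily small change of area. A bubble can be made tiny, and
whether it is counted on one side of $S$ or on the other affects the
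realization only by an isotopy in a tiny ball. Therefore all sufficiently
thin realizations of the tubings in $\xi$ lie in a single path component of
the space of colored Heegaard surfaces of area less than $W$. We denote this
component by $[\xi]$.

\subsection{Statement of the result}
For a generic metric there is exactly one minimal cycle of mass $W$.

\begin{theorem}\label{t:generic}
Let $g$ be generic. The minimal cycle of mass $W$ is a two--sided surface
$\Gamma$ of multiplicity one and index one. Moreover, $\Gamma$ can be colored
so that it carries a state whose realizations are isotopic to $H$.
\end{theorem}

\section{Overview of the proof}\label{s:overview}

Except in Subsection \ref{ss:main} and Section \ref{s:genus}, the metric $g$
is generic, $V=\sum n_i\Gamma^i$ is the minimal cycle of mass $W$, and
$\Gamma=\bigcup\Gamma^i$.

By Theorem \ref{t:WZ}, the homotopy classes of paths from $H_\eps$ to
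$H_{1-\eps}$ have only finitely many widths below $W+1$. By Lemma
\ref{l:paths} one of these equals $W$, and its cycle must be $V$. Hence the
one--sided components of $\Gamma$ are stable. Since $g$ is bumpy, each
$\Gamma^i$ is either strictly stable, or two--sided and unstable.

\subsection{Localization}
Let $\rho$ be a smooth function which equals
$\operatorname{dist}(\cdot,\Gamma)^2$ near $\Gamma$ and is positive off
$\Gamma$.

\begin{lemma}\label{l:local}
There are $\lambda>0$ and arbitrarily small $\eps>0$ such that, for every
$\delta>0$, some path from $H_\eps$ to $H_{1-\eps}$ satisfies
\begin{equation}\label{e:local}
|\Sigma_t|+\lambda\int_{\Sigma_t}\rho\le W+\delta\qquad\text{for all }t .
\end{equation}
\end{lemma}

\begin{proof}
The left side is the area in the metric $g_\lambda=(1+\lambda\rho)g$. By
Lemma \ref{l:paths} it suffices to show that $W(g_\lambda)=W$ for some
$\lambda>0$. Let $V_\lambda$ be the cycle given by Theorem \ref{t:SS} for
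$g_\lambda$. Its number of components and its multiplicities are bounded, by
the monotonicity formula. By Theorem \ref{t:cpt} and bumpiness, along a
sequence $\lambda\to0$ each component converges smoothly to a $g$--minimal
surface. Since $W(g_\lambda)\to W$, the linear independence of the areas
forces $V_\lambda\to V$. Now each $\Gamma^i$ is $g_\lambda$--minimal and has
no Jacobi field for $g$. So a component of $V_\lambda$ which converges to
$\Gamma^i$ is eventually equal to $\Gamma^i$. Thus $V_\lambda=V$, and its
$g_\lambda$--mass is $W$.
\end{proof}

\subsection{The reduced state}\label{ss:tubular}
Let $\varphi_i>0$ be a first eigenfunction of the Jacobi operator of
$\tilde\Gamma^i$. It is invariant under the deck transformation. Near
$\Gamma^i$ let $z$ be the signed distance divided by $\varphi_i$, evaluated
at the nearest point. For $i\in\cN$ the function $z$ is defined up to sign.
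We normalize the $\varphi_i$ to be so small that $N_s=\{|z|\le s\}$ is a
disjoint union of tubular neighborhoods of the $\Gamma^i$ for $s\le3$, and
that Lemma \ref{l:squeeze} below holds.

\begin{propos}[Invariance]\label{p:inv}
There is $\eta>0$ with the following property. Each colored Heegaard surface
$\Sigma$ with $|\Sigma\setminus N_1|<\eta$ determines a colored surface
$S^*(\Sigma)$, which is a union of two--sided components of $\Gamma$, and a
state $\xi^*(\Sigma)$ over it whose realizations are isotopic to $\Sigma$.
Both are constant along every path which satisfies
$|\Sigma_t\setminus N_1|<\eta$.
\end{propos}

No bound on the area inside $N_1$ is required here.

\subsection{Descent}
If $\Gamma$ has an unstable component, fix one and call it $K$, with first
eigenfunction $\varphi$. Let $\Phi_u$ be a flow, supported in the component
of $N_1$ around $K$, which for small $u$ maps $K$ to the normal graph of
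$u\varphi$. Fix $u_0>0$ so small that $u\mapsto|\Phi_u(K)|$ has negative
second derivative on $[-u_0,u_0]$. If $\Gamma$ has index at least two, the
area of normal graphs has a strict local maximum at $0$ on a plane of
functions containing $\varphi$. In that case we also take $u_0$ so small that
$\Phi_{u_0}(\Gamma)$ and $\Phi_{-u_0}(\Gamma)$ are joined by small graphs of
area less than $|\Gamma|$.

\begin{propos}[Descent]\label{p:descent}
Let $\delta>0$ be sufficiently small and let $\Sigma$ be a colored Heegaard
surface with $|\Sigma|\le W-\delta$ and $\int_\Sigma\rho\le2\delta/\lambda$.
Then one of the following holds.
\begin{itemize}
\item[(A)] $|S^*(\Sigma)|<W$ and $[\Sigma]=[\xi^*(\Sigma)]$.
\item[(B)] $V=\Gamma=S^*(\Sigma)$, the surface $\Gamma$ has an unstable
component, and $[\Sigma]=[\Phi_u\xi^*(\Sigma)]$ for $u=u_0$ or $u=-u_0$.
\end{itemize}
\end{propos}

\subsection{Proof of Theorem \ref{t:generic}}
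Take $\delta$ small and a path as in Lemma \ref{l:local}, whose ends have
area less than $W-\delta$. Consider the maximal intervals $[a,b]$ on which
$|\Sigma_t|\ge W-\delta$ and which contain a slice of area at least $W$.
There are finitely many of them. On each we have
$\int_{\Sigma_t}\rho\le2\delta/\lambda$ by \eqref{e:local}, and therefore
$|\Sigma_t\setminus N_1|<\eta$. By Proposition \ref{p:inv},
$\xi^*(\Sigma_a)=\xi^*(\Sigma_b)$.

Proposition \ref{p:descent} applies to $\Sigma_a$ and $\Sigma_b$, and the
same alternative holds for both. In case (A) we get $[\Sigma_a]=[\Sigma_b]$.
The same is true in case (B) if $\Gamma$ has index at least two, by the
choice of $u_0$. If this happened for every interval, we could replace each
$\{\Sigma_t\}_{t\in[a,b]}$ by a path of surfaces of area less than $W$,
contradicting Lemma \ref{l:paths}. So for some interval (B) holds and
$\Gamma$ has index one. The required state is $\xi^*(\Sigma_a)$. \qed

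\subsection{Proof of Theorems \ref{t:bumpy} and \ref{t:main}}\label{ss:main}
Let $g$ be arbitrary and choose generic metrics $g_k\to g$. Let $S_k$ be the
surface of Theorem \ref{t:generic} for $g_k$. By uniqueness it is the cycle of
Theorem \ref{t:SS}, so its genus is bounded and it is the limit of a min--max
sequence for $g_k$. Apply Theorem \ref{t:cpt} to the components of $S_k$.
Limits of disjoint components are disjoint or equal, by the maximum
principle. Hence a subsequence converges to a minimal cycle
$\sum n_i\Gamma^i$ of mass $\lim W(g_k)=W(g)$. A diagonal argument shows that
this cycle is the limit of a min--max sequence for $g$.

For $i\in\cN$ the number $n_i$ is even, since otherwise the middle sheet of
$S_k$ over the punctured surface $\Gamma^i$ would be non--orientable. If
$n_i\ge2$, then either one component of $S_k$ converges to $\Gamma^i$ with
multiplicity, or two disjoint components converge smoothly to it. In both
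cases $\tilde\Gamma^i$ has a positive Jacobi field. This proves (a).

Components with $n_i\ge2$ have index zero and nullity one. The others are
smooth limits of components of $S_k$. So (b) follows from $\ind S_k=1$ and
the continuity of eigenvalues. Parts (c) and (d) are proved in Section
\ref{s:genus}. Theorem \ref{t:bumpy} follows from (a), (b) and (c). \qed

\section{Proof of Proposition \ref{p:inv}. Part I: Moves}\label{s:moves}

\subsection{Compressing and forgetting}
Let $\xi$ be a state over $S$. Besides isotopies of $S$, we use two moves.

Let $D\subset\Omega_i$ be a disk with $D\cap S=\partial D$. Its boundary may
be inessential in $S$. The \emph{compression} $S_D$ is obtained by giving the
slab $\nb(D)$ the color $1-i$. Choose in $\xi$ a tubing disjoint from $D$ and
add to it an arc which crosses the slab. This cuts one handlebody along $D$
and leaves the others unchanged, so it gives a tubing of $S_D$. We call its
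state $\xi_D$. The realization changes only by an isotopy supported near $D$.

A \emph{part} of $S$ is a colored surface $S'$ which is a union of components
of $S$ and is colored like $S$ near these components. Let $R$ be a region of
$S'$ of color $i$. Then $X_i\cap R$, pushed off $\partial R$, is a
handlebody. It is the complement of a regular neighborhood of the union of
$\partial R$ and a graph. This graph consists of $\tau_i\cap R$ together with
spines of the handlebodies of color $1-i$ in $R$. We obtain a tubing of $S'$,
whose state we call $\pi_{S'}\xi$, and we say that the other components of
$S$ have been \emph{forgotten}. This is the usual amalgamation
\cite{Schu,La}. The realization changes only by an isotopy supported near the
regions which change color, whose handlebodies are shrunk onto spines.

\begin{lemma}\label{l:moves}
The states $\xi_D$ and $\pi_{S'}\xi$ depend only on $\xi$ and on $D$,
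respectively $S'$. Moreover:
\begin{itemize}
\item[(i)] compressions along disjoint disks commute;
\item[(ii)] $\pi_{S''}\pi_{S'}\xi=\pi_{S''}\xi$ if $S''$ is a part of $S'$;
\item[(iii)] if $\partial D\subset S'$, then
$\pi_{S'_D}(\xi_D)=(\pi_{S'}\xi)_D$, and otherwise
$\pi_{S'}(\xi_D)=\pi_{S'}\xi$.
\end{itemize}
\end{lemma}

\begin{proof}
Isotopies and slides of the tubing change $X_i\cap R$ by an isotopy in $R$. A
transfer of a bubble either leaves these handlebodies unchanged or transfers
a bubble between them. So $\pi_{S'}\xi$ is well defined.

Let $U$ be the region containing $D$, let $T=\partial J_U$ and
$U'=U\setminus\nb(D)$. If $D$ cuts a ball off $U$, the tubing can be isotoped
off this ball. Any splitting induced on the ball consists of bubbles, by
(H3), and $\xi_D$ is independent of the choices.

Let $D$ be essential in $U$. By (H1) we can align $T$ with $D$. The
compression body then has a spine which meets $D$ only in $\partial D$
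\cite[Section 2]{FS}, so there is a tubing disjoint from $D$. Conversely,
such a tubing makes $D$ aligned, with one exception: if $D$ cuts a ball off
$J_U$, we must first push this ball across $D$. In that case one component of
$U'$ is a punctured ball with its splitting of genus zero, and the other
inherits $T$.

Suppose that two such tubings give the surfaces $T$ and $h(T)$, with
$h\in\Diff_0(U)$. Apply (H2) to the disks $D$ and $h^{-1}(D)$, which are both
aligned with $T$. Each step is induced by an element of $\Diff_0(U)$ which
carries the splittings of the cut manifold before the step to those after
it, up to the transfer of a bubble. Composing these maps with $h$, we find
$f\in\Diff_0(U)$ which preserves $U'$ and carries the splittings of $U'$
induced by $T$ to those induced by $h(T)$, up to transfers of bubbles. By
Lemma \ref{l:cover}, $f$ preserves each component of $U'$ which is not simply
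connected, and fixes the isotopy class of its splitting. The simply connected
components are punctured balls, whose splittings consist of bubbles. Hence
the two tubings give the same state over $S_D$. Finally, a transfer of a
bubble in $\xi$ can be performed away from $D$. So $\xi_D$ is well defined.

To check (i)--(iii) we may now use any convenient tubing. By (H1) there is
one which misses all the disks involved, and then (i) is clear. The state
over a part is read off from the sets $X_i\cap R$. So it is not affected by an
isotopy of the realization supported away from that part. This gives (ii) and
the second half of (iii). For the first half, note that the tubing of
$\pi_{S'}\xi$ described above also misses $D$. The two orders then produce
the same tubing.
\end{proof}

Let $P$ be a surface transverse to $S$, and suppose that the circles of
$S\cap P$ bound given disks in $P$ which are nested or disjoint. To
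\emph{cut $S$ along $P$} means to compress along these disks, innermost ones
first. This removes all the circles of $S\cap P$. On a sphere we may use the
disks which miss a chosen point.

\subsection{The cost of a move}
\begin{lemma}\label{l:cost}
Let $|S|<W$. The component $[\xi]$ is not changed by:
\begin{itemize}
\item[(i)] an isotopy of $S$ through surfaces of area less than $W$;
\item[(ii)] a compression, with a thin slab, along a disk $D$ such that
$|S|+2|D|<W$;
\item[(iii)] forgetting the components inside a ball $B$ with
$\partial B\cap S=\emptyset$, provided that the area stays below $W$ while
$S\cap B$ is contracted radially towards the center.
\end{itemize}
\end{lemma}

\begin{proof}
In (i), carry thin tubes along. In (ii), shrink $\partial D$ across $D$ to a
small circle. This turns the neck into a thin tube, and adds at most two
copies of $D$ and a thin band. In (iii), first contract $S\cap B$ by a factor
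$\theta$, using (i). The move is then realized by a rescaled copy of a fixed
isotopy supported in $B$, which changes the area by $O(\theta^2)$.
\end{proof}

\section{Proof of Proposition \ref{p:inv}. Part II: Reductions}
\label{s:unique}

\subsection{Uniqueness}
Fix $s\in[1,3]$. The \emph{wall} $\partial N_s$ divides $M$ into compact
\emph{pieces}. A colored surface $S$ disjoint from the wall is
\emph{admissible} if each piece outside $N_s$ has all its boundary of one
color. A piece is \emph{odd} if its boundary has both colors. An odd piece is
therefore a product $\Gamma^i\times[-s,s]$. Let $S^*$ be the union of the
$\Gamma^i$ in the odd pieces, colored so as to agree with $S$ on the wall.

A move is \emph{in the piece $E$} if it changes neither the surface nor the
coloring outside the interior of $E$. To \emph{reduce in $E$} is to replace
$S\cap E$ with $S^*\cap E$ by a sequence of such moves. A \emph{reduction} is
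a sequence of moves, each in some piece, which ends at $S^*$.

\begin{lemma}\label{l:unique}
A state over an admissible surface can be reduced in each piece, and the
result does not depend on the moves used. All reductions of the state end at
the same state over $S^*$.
\end{lemma}

\begin{proof}
Moves in different pieces commute by Lemma \ref{l:moves}, so it suffices to
consider one piece $E$. If $E$ is not odd, $S\setminus E$ is a part of $S$.
The state $\pi_{S\setminus E}\xi$ is unchanged by moves in $E$, again by
Lemma \ref{l:moves}. Hence it is the only possible result.

Let $E=F\times I$ be odd. We construct a function $\red$ on states which is
obtained by reducing in $E$, is the identity when $S\cap E=S^*\cap E$, and is
invariant under all moves in $E$. The construction is by induction on the
largest genus $n$ of a component of $S\cap E$. No move increases $n$. Each
step is natural under isotopies.

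We call a surface isotopic in $E$ to $F\times\{\mathrm{pt}\}$ a \emph{level}.
A closed connected surface in $E$ which has no compressing disk with
essential boundary is a level or a sphere bounding a ball \cite{Wa2}. In this
proof a \emph{compressing disk} always has essential boundary, and the other
disks are called \emph{trivial}.

\smallskip
\emph{Step 1: $T=S\cap E$ is connected of genus $n$.}
If $T$ is a level, define $\red(\xi)$ by isotoping $T$ to $S^*\cap E$. Two
such isotopies differ by a diffeomorphism which, in each region, is supported
in a collar of the boundary. Since the handlebodies can be pushed off these
collars, the choice does not matter.

Otherwise $T$ has a compressing disk $D$ in $E$. The components of $T_D$ have
genus less than $n$, and we set $\red(\xi)=\red(\xi_D)$. We must show that
this is independent of $D$. For disjoint disks $D,D'$ the induction
hypothesis gives
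\[
\red(\xi_D)=\red((\xi_D)_{D'})=\red((\xi_{D'})_D)=\red(\xi_{D'}) .
\]
Two compressing disks on the same side of $T$ are joined by a chain of
compressing disks in which consecutive ones are disjoint, by surgery along
innermost circles and outermost arcs. So we are done unless $T$ has
compressing disks on both sides and any two disks on opposite sides intersect.

In that case let $C_0,C_1\subset E$ be maximal compression bodies on the two
sides of $T$. Fill in their boundary spheres which bound balls in $E$, and
let $Y=C_0\cup C_1$. Then $T$ is a strongly irreducible Heegaard surface of
$Y$, so $\partial Y$ is incompressible in $Y$ by \cite{CG}. By maximality it
is also incompressible in the complement of $Y$ in $E$. Hence $\partial Y$
consists of levels. Each $C_i$ contributes at least one of them, because $T$
is not null--homologous in $E$. Since $Y$ is connected, it is a product and
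$T$ separates its two boundary components. By (H3), $T$ has a bubble.

There are therefore compressing disks $D\subset\Omega_0$ and
$D'\subset\Omega_1$ whose boundaries cross once. Choose a tubing disjoint
from both, using (H1) in each of the two regions. The surfaces $T_D$ and
$T_{D'}$ are isotopic. Under this isotopy the arc added by the first
compression is a bubble in $\Omega_1$, and the arc added by the second is a
bubble in $\Omega_0$. So $\red(\xi_D)=\red(\xi_{D'})$, which completes Step 1.

\smallskip
\emph{Step 2: several components.}
The components of $S\cap E$ which separate the two ends of $E$ are linearly
ordered and odd in number. Call the first, third, fifth, \dots\ of them
\emph{principal}. For a principal $T$ we may forget all other components in
$E$. Write $\pi_T\xi$ for the result, and set $\red(\xi)=\red(\pi_T\xi)$.

Let $D$ be a compressing disk for $S$ in $E$. Each principal component $T$ of
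$S$ has a descendant $T'$ among the principal components of $S_D$. It is $T$
itself if $\partial D\not\subset T$, and otherwise it is the component of
$T_D$ homologous to $T$. Lemma \ref{l:moves}, Step 1 and the induction
hypothesis give
\begin{equation}\label{e:descendant}
\red(\pi_T\xi)=\red(\pi_{T'}\xi_D) .
\end{equation}
After finitely many compressions $S$ has no compressing disk in $E$. By an
innermost circle argument its components are then levels and spheres bounding
balls. So, to prove independence of $T$, it suffices by
\eqref{e:descendant} and Lemma \ref{l:moves}(ii) to treat the case in which
$S\cap E$ consists of three consecutive levels $T_1,T_2,T_3$.

Let $P$ and $Q$ be the splittings of the regions below $T_1$ and above $T_3$.
Amalgamate the splittings of the two intermediate regions along $T_2$. This
gives a Heegaard surface of the product between $T_1$ and $T_3$ which
separates its boundary components. By (H3) it is a level with, say, $k$
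bubbles. Amalgamation is associative \cite{La}, and amalgamation with a level
changes nothing. Hence $\pi_{T_1}\xi$ is given by $P$ and by $Q$ with $k$
bubbles, whereas $\pi_{T_3}\xi$ is given by $P$ with $k$ bubbles and by $Q$.
These define the same state over $S^*\cap E$.

Thus $\red$ is well defined, and it extends the function already constructed.
By \eqref{e:descendant} it is invariant under compressing disks. It is
invariant under forgetting, since a principal component of a part is
principal in $S$.

\smallskip
\emph{Step 3: trivial disks.}
Let $D$ be trivial. By Lemma \ref{l:moves}(iii) and Step 2 we may assume that
$S\cap E$ is a single component $T$. If $T$ is a level, $D$ cuts a ball off
one side of $T$ in $E$. Using a tubing which misses this ball, we see that
compressing along $D$ and forgetting the new sphere amounts to an isotopy.

Otherwise take a compressing disk $D'$. Isotope $\partial D'$ off the disk in
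$T$ bounded by $\partial D$, and remove the circles of $D\cap D'$ by surgery
on $D'$. Then $D'$ is disjoint from $D$, and
\[
\red(\xi)=\red(\xi_{D'})=\red((\xi_{D'})_D)=\red((\xi_D)_{D'})=\red(\xi_D),
\]
where the second equality is the induction hypothesis.
\end{proof}

\begin{remark}\label{r:walls}
Suppose that $S$ is admissible for two walls $\partial N_s$ and
$\partial N_{s'}$, $s<s'$, and that corresponding components of the walls
have the same color. Then the two walls give the same reduced state. Indeed,
we may forget everything outside $N_s$ and then reduce inside $N_s$. This is
a reduction for both walls.
\end{remark}

\subsection{Proof of Proposition \ref{p:inv}}\label{ss:cut}
Let $|\Sigma\setminus N_1|<\eta$. By the coarea formula and Sard's theorem,
there is $s\in(2,3)$ such that $\Sigma$ meets $\partial N_s$ transversally in
curves of total length
\begin{equation}\label{e:length}
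\ell\le C|\Sigma\setminus N_1| .
\end{equation}
Call $s\in(2,3)$ \emph{good} if the intersection is transverse and
$\ell<C\eta$. For small $\eta$, each of the curves then bounds a unique disk
of small diameter in the wall, and these disks have total area $O(\ell^2)$.
Cut $\Sigma$ along them and call the resulting state $\xi_s$.

The cut surface is admissible. Indeed, two boundary components of an outer
piece are joined by a fixed two--parameter family of disjoint arcs, and for
small $\eta$ most of these arcs miss $\Sigma$ and the small disks. The same
argument, applied to the gradient lines of $z$, shows that two good walls
receive corresponding colors. Let $\xi^*(\Sigma)$ be the reduction of
$\xi_s$.

This does not depend on $s$. Let $s'$ be another good value and let
$\xi_{s,s'}$ be obtained by cutting along both walls. The order is irrelevant
by Lemma \ref{l:moves}(i). The second cut consists of moves in the pieces of
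the first wall. So, by Lemma \ref{l:unique}, $\xi_s$ and $\xi_{s,s'}$ have the
same reduction for $\partial N_s$, and likewise $\xi_{s'}$ and $\xi_{s,s'}$
for $\partial N_{s'}$. Now apply Remark \ref{r:walls}.

Finally, consider a path $\Sigma_t$. A value $s$ which is good at $t_0$
remains good for nearby $t$, and the cut states then vary by an isotopy in
the complement of the wall. Hence $\xi^*(\Sigma_t)$ is locally constant. No
move changes the isotopy class of the realization. \qed

\section{Proof of Proposition \ref{p:descent}. Part I: Squeezing}
\label{s:squeeze}

The gradient lines of $z$ make each component of $N_s$ an $I$--bundle. Let
$q_\theta$, $0\le\theta\le1$, be the map which multiplies $z$ by $\theta$
along each fiber. Thus $p=q_0$ is the projection onto $\Gamma$.

\begin{lemma}[cf.\ \cite{MN1}]\label{l:squeeze}
In a small neighborhood of a stable component $\Gamma^i$, the maps $q_\theta$
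do not increase the area of any surface.
\end{lemma}

\begin{proof}
Let $f=1/|\nabla z|$ and $\nu=f\nabla z$. The maps $q_\theta$ form the flow of
$-zf\nu$. Since $\tilde\Gamma^i$ is strictly stable, the mean curvature
$h=\dv\nu$ of the level sets of $z$ satisfies $zh\ge0$ near $\Gamma^i$. Let
$\Pi$ be a plane with unit normal $\cos\beta\,\nu+\sin\beta\,e$, where $e$ is
a unit vector orthogonal to $\nu$. We have
$\partial_ef+f\langle\nabla_\nu\nu,e\rangle=0$, so the terms in
$\sin\beta\cos\beta$ cancel and
\[
\dv_\Pi(zf\nu)=zfh+\sin^2\beta\,
\bigl(1+z\,\partial_\nu f-zf\langle\nabla_e\nu,e\rangle\bigr) .
\]
This is nonnegative near $\Gamma^i$.
\end{proof}

The next lemma does not use minimality. It holds for any metric, and for any
$I$--bundle structure on $E$ with zero section $\Gamma^i$.

\begin{lemma}\label{l:sheets}
Let $\xi$ be a state over an admissible surface $S$, let $E$ be the component
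of $N_s$ around $\Gamma^i$, and put
$a=\sup_{0<\theta\le1}|q_\theta(S\cap E)|$. Then $|S^*\cap E|\le a$. If
$|S\setminus E|+a<W$, reducing in $E$ does not change $[\xi]$.
\end{lemma}

\begin{proof}
Let $\omega$ be a smooth positive density on $\Gamma^i$ of total mass
$|\Gamma^i|$. For a surface $T\subset E$ set
\[
A_\omega(T)=\int_{\Gamma^i}\#\bigl(T\cap p^{-1}(y)\bigr)\,\omega(y) .
\]
For the area density $\omega_0$ we have
$A_{\omega_0}(S\cap E)=\lim_{\theta\to0}|q_\theta(S\cap E)|\le a$. Hence some
fiber meets $S$ transversally in $m$ points, with $m|\Gamma^i|\le a$. If $E$
is odd then $m\ge1$, and the first claim follows.

\smallskip
\emph{Step 1: from area to intersection numbers.}
By Moser's theorem, a piecewise linear path of densities starting at
$\omega_0$ has the form $\omega=k^*\omega_0$ for an isotopy $k$ of
$\Gamma^i$. Lift $k$ to bundle maps $\hat k$ which preserve $|z|$. Then
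\[
|q_\theta\hat k(T)|\to A_\omega(T)\qquad\text{as }\theta\to0,
\]
uniformly for $T$ and $\omega$ in compact families. We first squeeze
$S\cap E$ by $q_\theta$, and then transport all later moves by
$q_\theta\hat k$, for one small $\theta$ chosen at the end. By Lemma
\ref{l:cost} it therefore suffices to reach $S^*\cap E$ by moves and changes
of $\omega$ whose cost, measured with $A_\omega$, is at most $a+\kappa$, where
$\kappa>0$ is arbitrary. Inverses of moves are allowed, since by Lemma
\ref{l:unique} they do not affect the final state.

Over a small disk $\Delta\subset\Gamma^i$ the surface $S$ consists of $m$
graphs. Any given finite sequence of moves as in Lemma \ref{l:cost},
supported outside $p^{-1}(\Delta)$, costs at most $m|\Gamma^i|+\kappa$ once
$\omega$ is sufficiently concentrated on $\Delta$. We can pass to such an
$\omega$ along a segment, because $A_\omega$ is affine in $\omega$. So, by
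induction on $m$, it suffices to show that such moves either produce a fiber
which meets $S$ transversally in fewer than $m$ points, or make $S\cap E$
empty or a single graph. A single graph is moved to $\Gamma^i$ along the
fibers, which does not change $A_\omega$.

\smallskip
\emph{Step 2: making $S$ horizontal.}
Choose disjoint arcs which cut $\Gamma^i\setminus\operatorname{int}\Delta$
into a disk. Let $R_l$ be the rectangles above them, which we may take
transverse to $S$. Cut along the circles of $S\cap R_l$. What remains in
$R_l$ is a system of arcs with $m$ endpoints on each vertical side. If some
arc returns to the side from which it starts, fewer than $m$ arcs join the
two sides. After an isotopy supported near $R_l$, the middle fiber of $R_l$
then meets $S$ in fewer than $m$ points, and we are done.

Otherwise we can make all the arcs transverse to the fibers. Cutting the
complement of $p^{-1}(\Delta)$ along the rectangles gives a ball $B$, and $S$
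meets $\partial B$ in $m$ circles which are graphs. Cut along a sphere just
inside $\partial B$ and forget what is inside this sphere. Now $S\cap B$
consists of $m$ disjoint disks, and an isotopy in $B$ makes them graphs. Thus
$S\cap E$ is transverse to all the fibers.

\smallskip
\emph{Step 3: removing two sheets.}
If $m\le1$ we are done. If $m\ge2$, some region of $S$ inside $E$ is an
$I$--bundle whose fibers are segments of the fibers of $p$. By (H3) its
tubing can be taken to consist of bubbles and one such segment $v$, which we
place over a point outside $\Delta$. Attach to $S$ a thin tube around $v$ and
delete $v$ from the tubing. This is the inverse of a compression along a
small disk. The fiber through $v$ now meets the surface in $m-2$ points.
\end{proof}

\section{Proof of Proposition \ref{p:descent}. Part II: Conclusion}
\label{s:descent}

Suppose that the proposition fails for surfaces $\Sigma^j$ and numbers
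$\delta_j\to0$. We pass to subsequences freely, and assume that
$S^*=S^*(\Sigma^j)$ does not depend on $j$. Let $\Gamma^u$ be the union of
the unstable components of $\Gamma$, and let $S^*_0=S^*\setminus\Gamma^u$.

\subsection{Step 1. The stable pieces}
We have $|\Sigma^j\setminus N_1|=O(\delta_j)$. Cut along a wall which
satisfies \eqref{e:length}. The disks have total area $O(\delta_j^2)$. So,
for large $j$, the cut surface has area at most $W-\delta_j/2$, and
$[\Sigma^j]$ is unchanged by Lemma \ref{l:cost}.

Next reduce in the pieces around the stable components. By Lemmas
\ref{l:squeeze} and \ref{l:sheets} this changes neither the component
$[\Sigma^j]$ nor the upper bound on the area. We obtain a state over
\[
S^j=S^*_0\cup S^j_1\cup S^j_2,\qquad |S^j|\le W-\delta_j/2,
\]
where $S^j_1$ lies in the pieces around $\Gamma^u$, and $S^j_2$ lies outside
$N_2$. Moreover $\int_{S^j}\rho\to0$. Hence $|S^j_2|\to0$, and $S^j_1$
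converges to a varifold $Z$ supported in $\Gamma^u$. Writing $\|Z\|$ for its
mass, we have
\begin{equation}\label{e:mass}
|S^*_0|<W,\qquad |S^*_0|+\|Z\|\le W .
\end{equation}

\subsection{Step 2. A definite gain}
We claim that there are a flow $\Psi_u$, supported in the components of $N_1$
around $\Gamma^u$, and numbers $u_1\ge0$ and $\gamma>0$ such that, for large
$j$,
\begin{equation}\label{e:gain}
|\Psi_u(S^j)|<W\quad\text{for }0\le u\le u_1,\qquad
|\Psi_{u_1}(S^j)|\le W-\gamma .
\end{equation}
Moreover $u_1$ can be taken as small as we wish.

If the second inequality in \eqref{e:mass} is strict, take $u_1=0$. Otherwise
$Z\neq0$. If $Z$ is not stationary, use a vector field along which its first
variation is negative. If $Z$ is stationary, the constancy theorem
\cite[41.1]{Si} shows that it has constant density on each component of
$\Gamma^u$. Choose a component where the density is positive, taking $K$ if
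possible, and use the flow along its first eigenfunction. The functions
$u\mapsto|\Psi_u(S^j)|$ converge in $C^2$ to a function which has a critical
point at $0$ and negative second derivative on some interval $[-u_1,u_1]$.
For large $j$ they are concave, and hence nonincreasing in one of the two
directions away from $0$. Reversing the flow if necessary, we get
\eqref{e:gain}.

When $Z=\Gamma^u$, we can and do take $\Psi_u=\Phi_{\pm u}$ and $u_1=u_0$.

\subsection{Step 3. The remaining pieces}
Put $\Psi=\Psi_{u_1}$. By \eqref{e:gain} we may replace $S^j$ with
$\Psi(S^j)$. Equivalently, from now on we measure areas in the metric
$g'=\Psi^*g$, in which $S^j$ has area at most $W-\gamma$.

Around $\Gamma^u$ choose $I$--bundle structures, with the same walls, whose
fibers are $g'$--orthogonal to $\Gamma^u$. The corresponding maps $q_\theta$
have differential of norm at most one at the points of $\Gamma^u$. Therefore,
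uniformly in $\theta$,
\[
|q_\theta(S^j_1)|\le|S^j_1|+C\int_{S^j_1}\sqrt\rho=|S^j_1|+o(1) .
\]
For large $j$, Lemma \ref{l:sheets} lets us reduce in these pieces. We are
left with $S^*\cup S^j_2$, whose area is at most $W-\gamma+o(1)$.

Cover $M\setminus N_2$ by finitely many balls $B_\sigma(x_k)$ such that the
balls $B_{3\sigma}(x_k)$ are embedded and disjoint from $N_1$. For each $k$ in
turn, choose a sphere centered at $x_k$, with radius between $2\sigma$ and
$3\sigma$, which meets the surface transversally in curves of length $o(1)$.
Cut along the small disks and forget what is inside the sphere. The disks and
the contracted components have area $o(1)$, so Lemma \ref{l:cost} applies.
Each step leaves a surface which misses $B_{2\sigma}(x_k)$ and lies within
distance $o(1)$ of the previous one. After the last step nothing is left of
$S^j_2$.

These last moves take place in the pieces of the wall $\partial N_1$. By
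Lemma \ref{l:unique} and Remark \ref{r:walls}, the final state is
$\xi^*(\Sigma^j)$. Returning to the metric $g$, we have proved that
\begin{equation}\label{e:final}
[\Sigma^j]=[\Psi\xi^*(\Sigma^j)] .
\end{equation}

\subsection{Step 4. The two alternatives}
Every fiber over $S^*\cap\Gamma^u$ meets $S^j_1$. Hence
$p_\#Z\ge S^*\cap\Gamma^u$ as measures, and $|S^*|\le W$ by \eqref{e:mass}.

If $|S^*|<W$, choose $u_1$ so small that $|\Psi_u(S^*)|<W$ for
$0\le u\le u_1$. Then \eqref{e:final} gives (A).

If $|S^*|=W$, then $S^*$ is a minimal cycle of mass $W$, so $V=\Gamma=S^*$. By
\eqref{e:mass}, $\Gamma^u\ne\emptyset$ and $\|Z\|\le|\Gamma^u|$. At points of
$\Gamma^u$ the Jacobian of $p$ is at most one, with equality only on the
tangent plane. Together with $p_\#Z\ge\Gamma^u$, this forces $Z=\Gamma^u$.
Thus $\Psi=\Phi_{\pm u_0}$, and \eqref{e:final} gives (B). In both cases we
have a contradiction. \qed

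\section{Considerations on \eqref{e:new} and \eqref{e:PR}}\label{s:genus}

We return to the surfaces $S_k\to\sum n_i\Gamma^i$ of Subsection
\ref{ss:main}. Each $S_k$ carries a state whose realizations are isotopic to
$H$. Fix a large $k$. Outside small balls around finitely many points, $S_k$
consists of $n_i$ sheets over each $\Gamma^i$. As in Step 2 of Lemma
\ref{l:sheets}, cut along the boundaries of these balls and forget what is
inside. After an isotopy we obtain a state over a surface $\hat S$ which
consists of $n_i$ parallel copies of $\Gamma^i$ for $i\in\cO$, and of $n_i/2$
parallel copies of $\partial\nb(\Gamma^i)$ for $i\in\cN$. By (H3), choose a
tubing $\tau$ which, in each $I$--bundle region between these copies or
around a one--sided $\Gamma^i$, consists of one fiber and bubbles.

\subsection{Proof of Theorem \ref{t:main}(c)}
Let $G$ be the connected graph obtained from $\hat S\cup\tau$ by collapsing
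each component of $\hat S$ to a point. Computing the Euler characteristic of
the realization gives
\[
\gen_0=\gen(\hat S)+b_1(G) .
\]
The term $\gen(\hat S)$ is the left side of \eqref{e:K}. For $i\in\cN$, the
region containing $\Gamma^i$ is a twisted $I$--bundle. Its fiber in $\tau$
has both ends on the same component of $\hat S$, so it is a loop in $G$.
Hence $b_1(G)\ge\#\cN$. \qed

\subsection{Proof of Theorem \ref{t:main}(d)}
Suppose that $n_i\ge3$ and that $\tilde\Gamma^i$ is not a sphere. Then some
component $T$ of $\hat S$ lies between two $I$--bundle regions $L_1$ and
$L_2$. Here $L_2$ is a product, and $L_1$ is twisted if $i\in\cN$. There is a
vertical annulus or M\"obius band $A_1\subset L_1$ which meets $T$ in a single
nonseparating curve. In the twisted case, take the band over a one--sided
curve with non--orientable complement. Choose a vertical annulus
$A_2\subset L_2$ whose boundary crosses this curve once.

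We may assume that the fiber of $\tau$ in $L_l$ lies on $A_l$, away from the
crossing, and that $\tau$ misses $A_1\cup A_2$ otherwise. Cut along these
fibers, $A_1$ and $A_2$ become disks on opposite sides of the realization
whose boundaries cross once. Hence $H$ is stabilized. \qed

\subsection{Proof of Corollary \ref{c:PR}}
The left side of \eqref{e:PR} exceeds that of \eqref{e:new} by
\[
\sum_{i\in\cN}\Bigl(\frac{n_i}2-1\Bigr) .
\]
In case (i), $\cN$ is empty by Theorem \ref{t:main}(a). In case (ii), $M$
contains no embedded projective plane, because a regular neighborhood of one
would be a punctured $\RP^3$. So $n_i=2$ for all $i\in\cN$, by (a) and (d).
\qed

\medskip
What our argument does not exclude is that, as generic metrics approach a
degenerate one, two or more distinct two--sided sheets collapse onto the
double cover of the same one--sided surface. For this reason \eqref{e:PR}
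remains open outside the cases of Corollary \ref{c:PR}.

\appendix

\section{Proof of Lemma \ref{l:paths}}\label{a:paths}

Let $W'$ be the infimum over paths. Take $\eps$ so small that $|H_t|<W/2$ for
$t\notin(\eps,1-\eps)$. Given a family $\psi(t,H_t)$, join $H_\eps$ to
$H_{t_0}$ through leaves, and then $H_{t_0}$ to $\psi(t_0,H_{t_0})$ through
diffeomorphisms from a compact family independent of $t_0$. For small $t_0$
all these surfaces have area less than $W$. Doing the same at the other end
gives $W'\le W$.

For the converse, identify a fixed open handlebody around $H_1$ with the
$1/4$--neighborhood, in the sup norm, of a subgraph of the cubical lattice in
$\mathbb R^3$. Let $\chi$ be a smooth nondecreasing function which equals $k$
on $[k-\frac13,k+\frac13]$ for every integer $k$, and set
\[
c_\theta(x)=(1-\theta)x+\theta\bigl(\chi(x_1),\chi(x_2),\chi(x_3)\bigr) .
\]
For $\theta<1$ these are embeddings of the handlebody into itself. On compact
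subsets they are uniformly Lipschitz and extend to isotopies of $M$, and
their two--dimensional Jacobians tend to zero uniformly as $\theta\to1$. Take
$\eps$ so small that $|c_\theta(H_{1-\eps})|<W/2$ for all $\theta$.

By isotopy extension, a path from $H_\eps$ to $H_{1-\eps}$ has the form
$\psi(t,H_t)$ with $\psi(\eps,\cdot)$ the identity. The map
$f=\psi(1-\eps,\cdot)$ preserves the handlebody $\bigcup_{t\ge1-\eps}H_t$.
Precede the path by the leaves $H_t$, $t\le\eps$. Follow it by
$c_\theta(H_{1-\eps})$, $0\le\theta\le\theta_0$, and then by
$c_{\theta_0}f(H_t)$, $t\ge1-\eps$. After reparametrization this is a family
in $\Lambda_H$. For $\theta_0$ close to $1$, all the added slices have area
less than $W/2$. Hence $W\le W'$. \qed

\section{Diffeomorphisms which preserve a disk}

\begin{lemma}\label{l:cover}
Let $D$ be a properly embedded disk in a compact, connected, orientable
$3$--manifold $U$, and let $f\in\Diff_0(U)$ preserve $U'=U\setminus\nb(D)$.
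Let $U_1$ be a component of $U'$ which is not simply connected. Then
$f(U_1)=U_1$, and every handlebody $J\subset\operatorname{int}U_1$ is
isotopic in $U_1$ to $f(J)$.
\end{lemma}

\begin{proof}
The group $\pi_1(U_1)$ is a free factor of $\pi_1(U)$. The corresponding
cover $\hat U$ consists of a copy of $U_1$ with one or two simply connected
manifolds $Y$ attached along the faces of $\nb(D)$. This copy is the only
component of the preimage of $U'$ which is not simply connected. Lift an
isotopy from the identity to $f$. Its final map must preserve the copy of
$U_1$. Hence $f(U_1)=U_1$, and $J$ is isotopic to $f(J)$ in $\hat U$.

The universal cover of $U$ embeds in that of its double, and the latter
embeds in $S^3$ by the prime decomposition and geometrization. Each $Y$ is
one side of a lifted disk in the universal cover of $U$. Removing from $S^3$
a thin slab on the other side of that disk, we embed $Y$ in a ball so that
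the attaching disk lies in the boundary of the ball. Thus $\hat U$ embeds in
the union of $U_1$ with one or two balls attached along disks. This union is
diffeomorphic to $U_1$ by a map which is the identity on $J\cup f(J)$. So $J$
and $f(J)$ are isotopic in $U_1$.
\end{proof}

\end{document}
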